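\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\Sm}{\mathcal{S}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Rot}{\operatorname{Rot}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\title{On equilibrium measures at tangent points}
\author{Claude}
\date{Autonomous unpublished manuscript}

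\begin{document}

\begin{abstract}
Let $\mu$ be the Riesz $s$-equilibrium measure on a compact set $K\subset\R^d$, with the logarithmic kernel when $s=0$. We prove that if $m-1\le s<m$, then $\mu$ is absolutely continuous with respect to $\HH^m$ on the set of all $m$-dimensional tangent points of $K$. This is a version of McMillan's theorem in every dimension and codimension. The proof also covers $m$-dimensional Lipschitz graphs with small constant. The range of $s$ is sharp, and for $m-2<s<m-1$ we show that the critical smoothness of an $m$-dimensional surface is $C^{m-s}$.

Other classical theorems on harmonic measure fail as soon as the codimension is two. We construct a purely unrectifiable Ahlfors $m$-regular set in $\R^{m+2}$ whose $(m-1)$-equilibrium measure is comparable to $\HH^m$, and a rectifiable Jordan curve in $\R^3$ whose logarithmic equilibrium measure has dimension less than one.
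\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Equilibrium measures and earlier work on their absolute continuity}
Fix $0\le s<d$. Let $k(x)=|x|^{-s}/s$ if $s>0$, and $k(x)=-\log|x|$ if $s=0$. The \emph{potential} and the \emph{energy} of a compactly supported measure $\mu$ on $\R^d$ are
\[
U\mu(x)=\int k(x-z)\,d\mu(z),\qquad \mathcal E(\mu)=\int U\mu\,d\mu .
\]
If a compact set $K\subset\R^d$ carries a probability measure of finite energy, then exactly one probability measure on $K$ has least energy. It is the \emph{$s$-equilibrium measure on $K$}. We always assume that it exists. When is it absolutely continuous with respect to the Hausdorff measure $\HH^m$? The state of this question depends on how $s$ compares with $d-2$.
\begin{itemize}
\item[(a)] For $s=d-2$, the equilibrium measure is a multiple of harmonic measure with pole at infinity. In a simply connected planar domain, harmonic measure is absolutely continuous if the boundary is rectifiable (F. and M. Riesz, see \cite{GM}). It is always absolutely continuous on the set of cone points (McMillan \cite{McM}), and it always has dimension one (Makarov \cite{Mak}). In higher dimensions, Dahlberg \cite{Dah} treated Lipschitz domains, and Akman, Azzam and Mourgoglou \cite{AAM} treated cone points. Conversely, harmonic measure can be equivalent to $\HH^{d-1}$ on a set of finite $\HH^{d-1}$ measure only if that set is rectifiable \cite{AHM}.
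\item[(b)] For $s>d-2$, there are results of Wallin \cite{Wal} on interior points, and of Hardin, Reznikov, Saff and Volberg \cite[Theorem 2.7]{HRSV} on $C^\infty$ hypersurfaces.
\item[(c)] For $s<d-2$, the maximum principle is lost. This range is unavoidable for $m$-dimensional sets with $m\le d-2$. D\k{a}browski and Orponen \cite{DO} recently proved that the logarithmic equilibrium measure is absolutely continuous on the $C^{1,\beta}$ arcs of a compact set in $\R^d$, with density in $L^p_{\mathrm{loc}}$ for all finite $p$. This is the closest predecessor of the present paper.
\item[(d)] David, Jeznach and Julia \cite{DJJ} found Ahlfors regular planar Cantor sets on which harmonic measure is comparable to Hausdorff measure. Further examples are due to Cai, Jeznach and Tolsa \cite{CJT1,CJT2}. By (a), such planar sets cannot have dimension one.
\end{itemize}
The first problem listed in \cite[Section 1.4]{DO} is to replace $C^{1,\beta}$ by Lipschitz regularity, and curves by $m$-dimensional surfaces with $s=m-1$. The second asks about absolute continuity on smooth $m$-dimensional surfaces for all $s\in(m-2,m)$. The fourth asks, among other things, whether the density is locally bounded.

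\subsection{New results}
Our main theorem assumes no regularity of $K$ as a whole. It concerns the points at which $K$ has a tangent plane. We write $\pi_P$ for the orthogonal projection onto a linear subspace $P$.

\begin{definition}[$K_{\tan}$]\label{d:tan}
A point $x\in K$ is an \emph{$m$-tangent point} if there is an $m$-plane $T$ such that
\begin{itemize}
\item[(i)] $\dist(a-x,T)=o(|a-x|)$ as $a\to x$ in $K$, and
\item[(ii)] for all $m$-planes $P$ close enough to $T$, and all $r>0$, the set $\pi_P(K\cap B(x,r))$ is a neighbourhood of $\pi_P(x)$ in $P$.
\end{itemize}
The set of $m$-tangent points is denoted $K_{\tan}$.
\end{definition}

\begin{thm}\label{main}
Let $1\le m\le d$ and $m-1\le s<m$. Let $\mu$ be the $s$-equilibrium measure on a compact set $K\subset\R^d$. Then $\mu$ is absolutely continuous with respect to $\HH^m$ on $K_{\tan}$. If $m=1$ and $K$ is connected, the same holds on the set of all points satisfying \textup{(i)}.
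\end{thm}

For example, the singular part of the logarithmic equilibrium measure on an arbitrary continuum in $\R^d$ lives on the points with no tangent line.

\begin{remark}
By Brouwer's theorem, (ii) holds if $K$ contains the image of a continuous map $\gamma$, defined near $0\in\R^m$, such that $\gamma(0)=x$ and $D\gamma(0)$ exists and has range $T$. So Theorem \ref{main} applies to $C^1$ submanifolds, and to the points of differentiability of a continuous graph. Some condition like (ii) is needed, since a null Cantor set in an $m$-plane can have positive capacity. The reverse absolute continuity is false in general, see \cite[Section 1.2]{DO}.
\end{remark}

Theorem \ref{main} will follow from a statement in which the tangent is replaced by a cone of fixed aperture. Given an $m$-plane $P$ and $\delta\in(0,1]$, we call $x\in K$ \emph{$\delta$-flat over $P$} if, for some $r>0$,
\begin{itemize}
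\item[(F1)] $|\pi_{P^\perp}(a-x)|\le\delta|\pi_P(a-x)|$ for all $a\in K\cap B(x,r)$, and
\item[(F2)] $\pi_P(K\cap B(x,r))$ is a neighbourhood of $\pi_P(x)$ in $P$.
\end{itemize}

\begin{thm}\label{technical}
Let $m,d,s,K,\mu$ be as in Theorem \ref{main}. There is $\delta=\delta(m,d,s)>0$ such that, for every $m$-plane $P$, the measure $\mu$ is absolutely continuous with respect to $\HH^m$ on the set of points which are $\delta$-flat over $P$. In particular, this holds in every open set where $K$ coincides with the graph of a $\delta$-Lipschitz function $\R^m\to\R^{d-m}$.
\end{thm}

This solves the first problem of \cite{DO} for small Lipschitz constants, in all dimensions and codimensions. The next theorem answers the second problem and the question of boundedness. Its part (b) also shows that Theorem \ref{main} fails for every $s<m-1$.

\begin{thm}\label{holder}
Let $0\le s<m\le d$.
\begin{itemize}
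\item[(a)] Suppose that $s>m-2$, $\beta\in(0,1]$ and $1+\beta>m-s$. If a compact set $K\subset\R^d$ coincides with an $m$-dimensional $C^{1,\beta}$ submanifold in an open set, then in that open set its $s$-equilibrium measure has a locally bounded density with respect to $\HH^m$.
\item[(b)] Suppose that $\beta\in(0,1)$ and $1+\beta<m-s$. Then there is a compact $C^{1,\beta}$ hypersurface in $\R^{m+1}$ whose $s$-equilibrium measure is supported on a set of dimension $s+1+\beta<m$.
\end{itemize}
\end{thm}

It is natural to ask whether tangents can be replaced by rectifiability, and whether absolute continuity in turn forces rectifiability. Both answers are negative.

\begin{thm}\label{cantor}
Let $m\ge1$ and $s=m-1$. There is $\kappa>0$ such that for every $t\in(m-\kappa,m]$ there is an Ahlfors $t$-regular Cantor set $K\subset\R^{m+2}$ whose $s$-equilibrium measure $\mu$ satisfies
\[
C^{-1}\HH^t|_K\le\mu\le C\,\HH^t|_K .
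\]
Moreover:
\begin{itemize}
\item[(a)] If $t=m$, then $K$ is purely $m$-unrectifiable.
\item[(b)] If $m=1$ and $t<1$, then $\mu$ is also the logarithmic equilibrium measure on a rectifiable Jordan curve $\gamma\subset\R^3$ containing $K$.
\end{itemize}
\end{thm}

Thus the theorem of \cite{AHM} has no analogue for equilibrium measures in any codimension above one, and the theorems of F. and M. Riesz and of Makarov fail in $\R^3$. The harmonic measure in higher codimension of David, Feneuil and Mayboroda \cite{DFM} is a different object, and is not considered here.

\subsection{The proofs: an outline}
Let $\alpha=m-s$. The potential $U\mu$ is at least a constant $V$ almost everywhere on $K$, and at most $V$ on $\spt\mu$. Suppose first that $K$ is a piece of $\R^m$. For $x\in\spt\mu$, the difference between $U\mu(x)$ and a suitable average of $U\mu$ at scale $r$ is at least a constant times $r^\alpha\mu(B(x,r))/r^m$. Since $x$ is a minimum point, the density is bounded. This is the mechanism of the Lewy--Stampacchia inequality \cite{LS}, see \cite{SV} for nonlocal operators.

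In general we project $\mu$ onto $\R^m$. Projection increases the potential by a non-negative \emph{defect}, and the density is then controlled by $\alpha$ derivatives of the defect. On a $C^{1,\beta}$ surface these are of lower order, and Theorem \ref{holder}(a) follows quickly (Section \ref{s:holder}).

At flat points the defect has the same order as the main term, and we only gain a factor $\delta^2$. Section \ref{s:sobolev} gives the corresponding $L^2$ estimate on Lipschitz graphs. The idea of comparing the graph potential with the flat one in Sobolev spaces comes from \cite{DO}, where it is carried out for curves. We cannot apply the estimate directly, since $\mu$ is not known to be in $L^2$ and $K$ need not be a graph. In Section \ref{s:main} we assume that a null set of flat points has positive mass, and stop at the balls where the density of $\mu$ first reaches a large value $\lambda$. Above the stopping scale, $K$ looks like a graph and $\mu$ looks like a function bounded by $\lambda$. The $L^2$ estimate then shows that the stopping balls carry only a fraction $O(\delta^4)$ of the mass, which is absurd.

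The examples are built in Sections \ref{s:spheres} and \ref{s:cantor}. As in \cite{DJJ}, we fix a measure on an abstract set and deform the set until the potential is constant. The new ingredient is a strong gradient of the potential. In its presence, small displacements along the gradient can correct any imbalance. The difficulty is to keep the gradient strong at all scales. In codimension two there is room to spread the mass orthogonally to the gradient, and we find a way of doing so which makes the gradient longer at \emph{every} point of the support. The growth of the gradient is reminiscent of Wolff's snowflakes \cite{Wol}, although the construction is different.

\subsection{Further research}
Some questions are not settled here.
\begin{enumerate}
\item Our method does not treat Lipschitz graphs with large constant. What happens for such graphs in codimension two?
\item How small can the dimension of the logarithmic equilibrium measure on a continuum in $\R^d$ be?
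\item Theorem \ref{holder} leaves out the borderline case $1+\beta=m-s$. What is the exact condition on the modulus of continuity of the tangent plane?
\end{enumerate}

\section{Preliminaries}

\subsection{Notation and classical potential theory}
Balls are closed unless stated otherwise. Implicit constants depend only on $m,d,s$, except where indicated. We use the letters $k$ and $U$ in every Euclidean space, and also write $k(r)$ for the value of $k$ on the sphere of radius $r$. Thus $k(r_1)-k(r_2)=\int_{r_1}^{r_2}r^{-s-1}\,dr$. We put $\alpha=m-s$. On $\R^m$, the Hardy--Littlewood maximal operator is $\MM$, and $\Delta^{\alpha/2}$ is the Fourier multiplier with symbol $|\xi|^\alpha$.

Points of $\R^d$ are written $w=(w',w'')\in\R^m\times\R^{d-m}$. The projections to $\R^m$ of a set $F$ and of a measure $\nu$ are denoted $F'$ and $\nu'$. The following facts can be found in \cite[Chapter 4]{BHS}.

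\begin{thm}\label{frostman}
Let $\mu$ be the $s$-equilibrium measure on $K$, and let $V=\mathcal E(\mu)$. Then $U\mu\le V$ on $\spt\mu$, and the set $\{x\in K:U\mu(x)<V\}$ is null for every measure of finite energy. Conversely, suppose that $\mu$ is a probability measure on $K$, and that for some finite constant $c$ we have $U\mu=c$ on $\spt\mu$ and $U\mu\ge c$ on $K$. Then $\mu$ is the equilibrium measure on $K$.
\end{thm}

By Frostman's lemma, $U\mu\ge V$ holds $\HH^m$ almost everywhere on $K$ when $m>s$. Also, $\mu$ has no atoms.

\subsection{A mean value identity}
Assume $0<\alpha<2$. Let $p_r$ be the probability density on $\R^m$ given by
\[
p_r(y)=c\,r^\alpha(r^2+|y|^2)^{-(m+\alpha)/2}.
\]
We will use the classical formula
\begin{equation}\label{conv}
(k*p_r)(x)=k\big(\sqrt{|x|^2+r^2}\big),\qquad x\in\R^m .
\end{equation}
If $s=0$, then $m=\alpha=1$ and this is the Poisson formula in a half-plane. If $s>0$, note that the potential of surface measure on $S^m$ is constant on $S^m$. Stereographic projection turns this into $k*p_1=c(1+|x|^2)^{-s/2}$, and letting $|x|\to\infty$ gives $c=1/s$.

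\begin{lemma}\label{l:mean}
Let $\tau$ be a finite, compactly supported measure on $\R^m$ with $U\tau(x)<\infty$. Put $J\tau(x,r)=r^{-\alpha}\big(U\tau(x)-(p_r*U\tau)(x)\big)$. Then $J\tau(x,r)$ is finite, and
\[
J\tau(x,r)\gtrsim r^{-\alpha}\int_{B(x,10r)}|x-z|^{-s}\,d\tau(z)\gtrsim\frac{\tau(B(x,10r))}{r^m}.
\]
\end{lemma}

\begin{proof}
By \eqref{conv}, $r^\alpha J\tau(x,r)$ is the $\tau$-integral of $k(x-z)-k(\sqrt{|x-z|^2+r^2})$. This function is non-negative, and it is $\gtrsim|x-z|^{-s}$ when $|x-z|\le10r$.
\end{proof}

Fix a smooth radial probability density $q$ supported in $B(0,\frac14)\subset\R^m$, and let $q_r(y)=r^{-m}q(y/r)$.

\begin{lemma}\label{l:max}
If $\varphi$ is a bounded function with $\Delta^{\alpha/2}\varphi\in L^2(\R^m)$, then
\[
|((q_r-p_r)*\varphi)(x)|\lesssim r^\alpha\,\MM(\Delta^{\alpha/2}\varphi)(\zeta),\qquad\zeta\in B(x,r).
\]
\end{lemma}

\begin{proof}
By scaling, take $r=1$. Let $\Psi=k*(q-p_1)$. By \eqref{conv} and the symmetry of $q$, the function $\Psi$ is smooth and $|\nabla^j\Psi(y)|\lesssim_j(1+|y|)^{-s-2-j}$. The kernel $k$ is a multiple of the fundamental solution of $\Delta^{\alpha/2}$ on $\R^m$, so $(q-p_1)*\varphi=c\,\Psi*\Delta^{\alpha/2}\varphi$. The claim follows since $s+2>m$.
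\end{proof}

\subsection{The defect of the projection}
For $w\in\R^d$ with $w'\neq0$, let
\[
D(w)=k(w')-k(w)=\frac{1}{2|w'|^{s}}\int_0^{|w''|^2/|w'|^2}(1+t)^{-s/2-1}\,dt .
\]
Then $0\le D(w)\le\frac12|w''|^2|w'|^{-s-2}$. For $\delta\in(0,1]$ define
\[
Q_\delta(w)=\delta^{-2}D(w',\delta w'')=\frac{1}{2|w'|^{s}}\int_0^{|w''|^2/|w'|^2}(1+\delta^2t)^{-s/2-1}\,dt .
\]
This function is even and homogeneous of degree $-s$. For every $C_0$ and $j\ge0$,
\begin{equation}\label{Qbounds}
|\nabla^jQ_\delta(w)|\lesssim_{j,C_0}|w'|^{-s-j}\quad\text{when }|w''|\le C_0|w'|,
\end{equation}
uniformly in $\delta$.

\subsection{Proof of Theorem \ref{main} assuming Theorem \ref{technical}}
A tangent point is $\delta$-flat over every plane close enough to its tangent plane. So the first claim follows by applying Theorem \ref{technical} to a countable dense family of planes.

Now let $m=1$ and let $K$ be connected. Since $\mu$ has no atoms, it suffices to fix a line $P$, identified with $\R$, and a small $r>0$, and to prove the following. Among the points satisfying (F1) with radius $4r$, only finitely many violate (F2) with radius $4r$.

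Let $x$ satisfy (F1) with radius $4r<\diam K$. The component of $x$ in $K\cap B(x,r)$ reaches the boundary of the ball. By (F1), its projection contains $[\pi_Px,\pi_Px+r/2]$ or $[\pi_Px-r/2,\pi_Px]$. Suppose that two distinct points $x,\tilde x$ are both of the first kind, and $|x-\tilde x|<r/2$. Their projections differ by (F1), say $\pi_P\tilde x<\pi_Px$. Then $\pi_Px$ is interior to the interval belonging to $\tilde x$, so $x$ satisfies (F2). Hence the points of the first kind which violate (F2) are $r/2$-separated. The same goes for the second kind. \qed

\section{Bounded density on $C^{1,\beta}$ surfaces}\label{s:holder}

Here we prove Theorem \ref{holder}(a). The argument also serves as a model for Section \ref{s:main}. It suffices to show that $\mu(B(x_0,r))\lesssim r^m$ for small $r$ and for $x_0\in\spt\mu$ in the given open set. In this section constants may depend on $K$ and $\beta$, but they are locally uniform in $x_0$.

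Choose coordinates in which $x_0=0$ and the tangent plane is $\R^m$. There is $r_0\in(0,\frac14)$ such that all $z\in K\cap B(0,4r_0)$ satisfy $|z''|\lesssim|z'|^{1+\beta}$, and such that each $y\in\R^m$ with $|y|\le r_0$ is the projection of a point $a(y)\in K\cap B(0,2r_0)$. Let $\nu=\mu|_{B(0,4r_0)}$ and $f=V-U(\mu-\nu)$. The function $f$ is smooth on $B(0,2r_0)$. By Theorem \ref{frostman} and $D\ge0$, for almost every $|y|\le r_0$,
\begin{align*}
U\nu'(0)&\le f(0)+\int D(-z)\,d\nu(z),\\
U\nu'(y)&\ge f(a(y))+\int_{|z'|>2|y|}D(a(y)-z)\,d\nu(z).
\end{align*}
We have $D(-z)\lesssim|z'|^{2\beta-s}$, and in particular $U\nu'(0)\lesssim1$. For $|z'|>2|y|$, Taylor's formula and \eqref{Qbounds} with $\delta=|z'|^\beta$ give
\[
D(a(y)-z)=D(-z)+y\cdot\nabla_{w'}D(-z)+O\big(|y|^2|z'|^{2\beta-s-2}+|y|^{1+\beta}|z'|^{\beta-s-1}\big).
\]
The first error term is at most the second. Also $f(a(y))=f(0)+y\cdot\nabla_{w'}f(0)+O(|y|^{1+\beta})$. Therefore, for almost every $|y|\le r_0$,
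\begin{multline*}
U\nu'(0)-U\nu'(y)\le\ell(y)+C|y|^{1+\beta}+C\int_{|z'|\le2|y|}|z'|^{2\beta-s}\,d\nu(z)\\
+C|y|^{1+\beta}\int_{|z'|>2|y|}|z'|^{\beta-s-1}\,d\nu(z),
\end{multline*}
where $\ell$ is bounded and odd. For $|y|>r_0$, the left side is at most $C\log(2+|y|)$.

Integrate against $r^{-\alpha}p_r(y)\sim(r+|y|)^{-m-\alpha}$. The term $\ell$ drops out. Since $1+\beta>\alpha$, Fubini's theorem gives, for $J(r)=J\nu'(0,r)$,
\[
J(r)\lesssim1+\int\frac{|z'|^{2\beta-s}}{(r+|z'|)^\alpha}\,d\nu(z).
\]
By Lemma \ref{l:mean}, the region $|z'|\le r$ contributes $\lesssim r^{2\beta}J(r)$, and the region $2^{j-1}r<|z'|\le2^jr$ contributes $\lesssim(2^jr)^{2\beta}J(2^jr)$. Moreover $J$ is bounded on $[\epsilon,\infty)$, for each $\epsilon>0$, by a locally uniform constant $C_\epsilon$. Hence
\[
\sup_{t\ge r}J(t)\le C_\epsilon+C\epsilon^{2\beta}\sup_{t\ge r}J(t),\qquad 0<r<\epsilon .
\]
For small $\epsilon$ the last term can be absorbed. So $J$ is bounded, and Lemma \ref{l:mean} gives $\mu(B(0,r))\le\nu'(B(0,r))\lesssim r^m$ for $r\le r_0$. \qed

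\section{Sobolev bounds for graph potentials}\label{s:sobolev}

In this section and the next, $0<\alpha\le1$. Let $A\colon\R^m\to\R^{d-m}$ be $1$-Lipschitz, and write $\Gamma y=(y,A(y))$. We quote two results from Calder\'on--Zygmund theory. The first goes back to Coifman, McIntosh and Meyer \cite{CMM}. In this form it follows from \cite{Dav} or \cite[Theorem 1.3]{Tol}, together with Cotlar's inequality. The second is due to Christ and Journ\'e \cite{CJ}.

\begin{thm}\label{t:CMM}
Let $\mathcal K$ be odd and smooth on $\R^d\setminus\{0\}$, with $|\nabla^j\mathcal K(w)|\le C_j|w|^{-m-j}$ for all $j\ge0$. Then
\[
T_*g(y)=\sup_{\epsilon>0}\Big|\int_{|y-\zeta|>\epsilon}\mathcal K(\Gamma y-\Gamma\zeta)g(\zeta)\,d\zeta\Big|
\]
is bounded on $L^2(\R^m)$, with norm depending only on $m,d$ and the constants $C_j$.
\end{thm}

\begin{thm}\label{t:CJ}
Let $\Theta_tg(y)=\int\theta_t(y,\zeta)g(\zeta)\,d\zeta$, where $|\theta_t|+t|\nabla_\zeta\theta_t|\lesssim t^{-m}\mathbf 1_{\{|y-\zeta|\le Ct\}}$. If $|\Theta_t1(y)|^2\,dy\,dt/t$ is a Carleson measure with constant $\lesssim1$, then $\int_0^\infty\|\Theta_tg\|_2^2\,dt/t\lesssim\|g\|_2^2$.
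\end{thm}

\begin{proposition}\label{p:sobolev}
Let $Q$ be even, smooth on $\R^d\setminus\{0\}$ and homogeneous of degree $-s$. For bounded, compactly supported $g$, the bounded function
\[
\Phi_g(y)=\int Q(\Gamma y-\Gamma\zeta)g(\zeta)\,d\zeta
\]
satisfies $\|\Delta^{\alpha/2}\Phi_g\|_2\lesssim\|g\|_2$. The constant depends on $Q$ only through bounds for its derivatives on the unit sphere.
\end{proposition}

\begin{proof}
Let $\alpha=1$. Multiply $Q$ by a smooth radial function which vanishes for $|w|\le\epsilon$ and equals one for $|w|\ge2\epsilon$. The gradients of the resulting kernels are odd, and satisfy the hypotheses of Theorem \ref{t:CMM} uniformly in $\epsilon$. By the chain rule, the corresponding potentials have gradients of $L^2$ norm $\lesssim\|g\|_2$. They converge uniformly to $\Phi_g$, so $\|\nabla\Phi_g\|_2\lesssim\|g\|_2$.

Let $\alpha<1$. Choose $\psi\in C_c^\infty(0,\infty)$ with $\int\psi(t)\,dt/t=1$ and $\int\psi(t)t^\alpha\,dt/t=0$. Put $\phi(w)=Q(w)\psi(|w|)$ and
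\[
\Theta_tg(y)=t^{-m}\int\phi\Big(\frac{\Gamma y-\Gamma\zeta}{t}\Big)g(\zeta)\,d\zeta .
\]
By homogeneity, $\Phi_g=\int_0^\infty t^\alpha\Theta_tg\,dt/t$. Since $0<\alpha<1$, the integral $\int_0^\infty(t|\xi|)^{2\alpha}(1+t^2|\xi|^2)^{-1}\,dt/t$ is a finite constant. So Plancherel and Cauchy--Schwarz give
\begin{equation}\label{Jmethod}
\|\Delta^{\alpha/2}\Phi_g\|_2^2\lesssim\int_0^\infty\big(\|\Theta_tg\|_2^2+\|t\nabla\Theta_tg\|_2^2\big)\,\frac{dt}t .
\end{equation}
Up to the bounded factor $\nabla\Gamma(y)$, the operator $t\nabla\Theta_t$ has the same form as $\Theta_t$, with $\nabla\phi$ in place of $\phi$. Both $\phi$ and $\nabla\phi$ have integral zero over every linear $m$-plane. For $\phi$ this follows from the second condition on $\psi$ in polar coordinates, and for $\nabla\phi$ from oddness.

It remains to check the Carleson condition of Theorem \ref{t:CJ} for any $\phi\in C_c^\infty(\R^d)$ with this property. Let $A_t=A*q_t$. Subtracting the integral over the graph of the linear map $\nabla A_t(y)$, we get
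\[
|\Theta_t1(y)|^2\lesssim t^{-m-2}\int_{|h|\le Ct}|A(y+h)-A(y)-\nabla A_t(y)h|^2\,dh .
\]
As an operator on $A$, the expression inside the modulus has symbol $O(\min\{t^2|\xi|^2,1\})$. By Plancherel, the integral of the right side against $dy\,dt/t$ is $\lesssim\|\nabla A\|_2^2$. This is the $L^2$ case of Dorronsoro's estimate \cite{Dor}. To obtain the Carleson condition over a ball $B(y_0,r)$, apply it to $A-A(y_0)$ multiplied by a cut-off at scale $Cr$. The proposition now follows from \eqref{Jmethod}.
\end{proof}

\section{Absolute continuity at flat points}\label{s:main}

We may take $P=\R^m$. Theorem \ref{technical} reduces to the following statement.

\begin{proposition}\label{p:core}
The following holds if $\delta=\delta(m,d,s)$ is small enough. Let $\Omega\subset\R^d$ be open and let $F\subset K\cap\Omega$ be compact. Assume that
\begin{equation}\label{cone}
|a''-x''|\le\delta|a'-x'|,\qquad x\in F,\ a\in K\cap\Omega,
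\end{equation}
and that $(K\cap\Omega)'$ is a neighbourhood of $F'$. If $F'$ has Lebesgue measure zero, then $\mu(F)=0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{technical}]
If (F1) and (F2) hold for some radius, they hold for all smaller radii, because (F1) gives $|a-x|\le2|a'-x'|$. So every flat point $x$ has the following property. There are an open ball $\Omega$ and a closed ball $B\subset\Omega$, with rational centres and radii, such that $x\in B$, the set $(K\cap\Omega)'$ is a neighbourhood of $B'$, and the inequality in \eqref{cone} holds for all $a\in K\cap\Omega$. For a fixed pair $(\Omega,B)$, the points $x\in K\cap B$ with the last property form a compact set. By Proposition \ref{p:core}, its compact $\HH^m$-null subsets are $\mu$-null. Inner regularity finishes the proof.
\end{proof}

We now prove Proposition \ref{p:core}. Suppose that $\mu(F)>0$. We may assume $F\subset\spt\mu$.

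\subsection{Normalisations}
Dilate the last $d-m$ coordinates by $1/\delta$, keeping the names of all sets and measures. Then \eqref{cone} holds with constant $1$, and the kernel defining $U$ on $\R^d$ becomes
\begin{equation}\label{newkernel}
k(w',\delta w'')=k(w')-\delta^2Q_\delta(w)\le k(w').
\end{equation}
Let $Q$ be $Q_\delta$ multiplied by a fixed smooth cut-off in the variable $|w''|^2/|w'|^2$, so that $Q=Q_\delta$ for $|w''|\le20|w'|$, and $Q=0$ for $|w''|\ge21|w'|$. By \eqref{Qbounds}, Proposition \ref{p:sobolev} applies to $Q$ with a constant independent of $\delta$.

The set $F$ is a $1$-Lipschitz graph over $F'$. By Kirszbraun's theorem it lies on the graph $\Gamma y=(y,A(y))$ of a $1$-Lipschitz function on $\R^m$. From \eqref{cone},
\begin{equation}\label{neargraph}
|a''-A(a')|\le2\dist(a',F'),\qquad a\in K\cap\Omega .
\end{equation}

Let $\nu$ be the restriction of $\mu$ to an open neighbourhood of $F$ in $\Omega$, so small that $\|\nu\|\le2\mu(F)$. The function $V-U(\mu-\nu)$ is smooth near $F$. Let $f$ be a compactly supported Lipschitz function on $\R^d$ which agrees with it near $F$. Then
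\begin{equation}\label{onF}
U\nu\le f\quad\text{on }F .
\end{equation}
By \eqref{neargraph}, the covering hypothesis and Theorem \ref{frostman}, there is a bounded open set $W\supset F'$ such that
\begin{equation}\label{onW}
\text{for a.e. }y\in W\text{ there is }a\in K\cap\Omega\text{ with }a'=y\text{ and }U\nu(a)\ge f(a).
\end{equation}
All these objects are now fixed, and a parameter $\lambda$ will tend to infinity. We write $C_*$ for constants which may depend on anything but $\lambda$. The constants $C$, $c$ and the implicit constants still depend only on $m,d,s$.

\subsection{The stopping balls}
For $x\in F'$, let $r(x)=\sup\{r\geq0:\nu'(B(x,r))\ge\lambda r^m\}$. Then $r(x)\le(\|\nu\|/\lambda)^{1/m}$. Since $F'$ is Lebesgue null, $r(x)>0$ for $\nu'$ almost every $x\in F'$. At such points,
\[
\nu'(B(x,r(x)))\ge\lambda r(x)^m,\qquad\nu'(B(x,t))\le\lambda t^m\quad\text{for }t>r(x).
\]
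Since $\nu'(F')\ge\|\nu\|/2$, the $5r$-covering theorem gives finitely many disjoint balls $B(x_i,r_i)$, with $x_i\in F'$ and $r_i=r(x_i)>0$, such that
\begin{equation}\label{packing}
\lambda\sum_ir_i^m\gtrsim\|\nu\| .
\end{equation}
Define
\[
\rho(y)=\min_i\,(r_i+|y-x_i|).
\]
This function is $1$-Lipschitz and bounded below by a positive number. It satisfies $\rho\ge\dist(\cdot,F')$, and $\rho(x_i)=r_i$ by disjointness. If $t\ge\rho(y)$, then $B(y,t)\subset B(x_i,2t)$ for some $i$ with $r_i\le t$. Hence $\nu'(B(y,t))\le2^m\lambda t^m$.

For $z\in K\cap\Omega$, let $B_z=B(z',\rho(z')/8)\subset\R^m$, and put
\[
g=\int\frac{\mathbf 1_{B_z}}{|B_z|}\,d\nu(z).
\]
On $B_z$ we have $\rho\sim\rho(z')$. So the previous bound gives $g\lesssim\lambda$. As $\int g=\|\nu\|$,
\begin{equation}\label{gL2}
\|g\|_2^2\lesssim\lambda\|\nu\| .
\end{equation}
If $t\ge\rho(y)$ and $z'\in B(y,t)$, then $B_z\subset B(y,2t)$. Thus
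\begin{equation}\label{Mg}
\nu'(B(y,t))\lesssim t^m\MM g(y),\qquad t\ge\rho(y).
\end{equation}
We also need the Marcinkiewicz integral
\[
\Sm h(y)=\int\frac{\rho(\zeta)^\alpha|h(\zeta)|}{(\rho(\zeta)+|y-\zeta|)^{m+\alpha}}\,d\zeta .
\]
It is bounded on $L^2$, because $\int\Sm h\,|\psi|\lesssim\int|h|\,\MM\psi$. By the definition of $g$,
\begin{equation}\label{Sg}
\int\frac{\rho(z')^\alpha}{(\rho(z')+|y-z'|)^{m+\alpha}}\,d\nu(z)\lesssim\Sm g(y).
\end{equation}

\subsection{The defect above the stopping scale}
The next lemma replaces the defect by a single Sobolev function on $\R^m$.

\begin{lemma}\label{l:obstacle}
There are a bounded function $\Phi$ and a function $e\ge0$ on $\R^m$ such that
\[
|\Phi(y)|\lesssim\|\nu\|\rho(y)^{-s},\qquad\|\Delta^{\alpha/2}\Phi\|_2+\|e\|_2\lesssim\|g\|_2,
\]
and such that, whenever $y\in\R^m$, $a\in K\cap\Omega$ and $|a'-y|\le\rho(y)/2$,
\begin{equation}\label{far}
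\Big|\int_{|z'-y|>4\rho(y)}Q_\delta(a-z)\,d\nu(z)-\Phi(y)\Big|\le\rho(y)^\alpha e(y).
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi$ be smooth, with $\chi=0$ on $[0,\frac14]$ and $\chi=1$ on $[\frac12,\infty)$. For $z\in K\cap\Omega$ put
\[
b_z(y)=\chi\Big(\frac{|y-z'|}{\rho(z')}\Big)\frac1{|B_z|}\int_{B_z}\big[Q(\Gamma y-z)-Q(\Gamma y-\Gamma\zeta)\big]\,d\zeta ,
\]
and define $\Phi=\Phi_g+\int b_z\,d\nu(z)$.

Write $R=\rho(z')+|y-z'|$, which is comparable to $\rho(y)+|y-z'|$. By \eqref{neargraph}, $|z-\Gamma\zeta|\le3\rho(z')$ for $\zeta\in B_z$. Where the cut-off is non-zero, the segment joining the two arguments of $Q$ stays at distance $\gtrsim R$ from the origin. Hence
\[
|b_z(y)|+R|\nabla b_z(y)|\lesssim\rho(z')R^{-s-1}.
\]
If $\alpha=1$, this gives $|\nabla b_z|\lesssim\rho(z')R^{-m-1}$. If $\alpha<1$, then $s+1>m$ and $\|b_z\|_1\lesssim\rho(z')^\alpha$. Splitting the next integral at $|\tilde y-y|=R/2$, we find
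\[
|\Delta^{\alpha/2}b_z(y)|\lesssim\int\frac{|b_z(y)-b_z(\tilde y)|}{|y-\tilde y|^{m+\alpha}}\,d\tilde y\lesssim\rho(z')R^{-m-1}+\rho(z')^\alpha R^{-m-\alpha}\lesssim\frac{\rho(z')^\alpha}{R^{m+\alpha}} .
\]
In both cases, \eqref{Sg} and Proposition \ref{p:sobolev} give $\|\Delta^{\alpha/2}\Phi\|_2\lesssim\|g\|_2$.

By construction, $\Phi(y)=\int\widetilde Q(y,z)\,d\nu(z)$, where
\begin{equation}\label{Qtilde}
|\widetilde Q(y,z)|\lesssim R^{-s},\qquad\widetilde Q(y,z)=Q(\Gamma y-z)\quad\text{if }|y-z'|\ge\rho(z')/2 .
\end{equation}
This proves the pointwise bound for $\Phi$.

Fix $y$ and abbreviate $\rho=\rho(y)$. By \eqref{neargraph}, the points $a$ in the statement lie in the convex set
\[
\mathcal B=\{a:|a'-y|\le\rho/2,\ |a''-A(y)|\le4\rho\},
\]
which also contains $\Gamma y$. Let $a\in\mathcal B$, and let $z\in K\cap\Omega$ satisfy $|z'-y|>4\rho$. Then $\rho(z')\le\frac54|z'-y|$, and $w=a-z$ satisfies $|w'|\ge\frac78|z'-y|$ and $|w''|\le5|z'-y|$. So $Q_\delta(w)=Q(w)$. Let $H(a)$ denote the integral in \eqref{far}, for $a\in\mathcal B$. By \eqref{Qtilde} and \eqref{Mg},
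\[
|H(\Gamma y)-\Phi(y)|\lesssim\rho^{-s}\nu'(B(y,4\rho))\lesssim\rho^\alpha\MM g(y).
\]
For $j\in\{1,2\}$ with $j>\alpha$, a sum over dyadic annuli gives
\[
|\nabla^jH|\lesssim\int_{|z'-y|>4\rho}|z'-y|^{-s-j}\,d\nu(z)\lesssim\rho^{\alpha-j}\MM g(y)\quad\text{on }\mathcal B .
\]
If $\alpha<1$, we take $j=1$ and obtain \eqref{far} with $e=C\MM g$.

If $\alpha=1$, we take $j=2$, and it remains to estimate
\[
\nabla H(\Gamma y)=\int_{|z'-y|>4\rho}\nabla Q(\Gamma y-z)\,d\nu(z).
\]
Replace $z$ by $\Gamma\zeta$ in the integrand, and average over $\zeta\in B_z$. By \eqref{Sg} the error is $\lesssim\Sm g(y)$. Next replace the condition $|z'-y|>4\rho$ by $|\zeta-y|>4\rho$. The two can differ only if $3\rho\le|\zeta-y|\le5\rho$, so the error is $\lesssim\MM g(y)$. What remains is bounded by $T_*g(y)$, where $T_*$ is the operator of Theorem \ref{t:CMM} for the odd kernel $\nabla Q$. So \eqref{far} holds with $e=C(\MM g+\Sm g+T_*g)$.
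\end{proof}

\subsection{Conclusion of the proof}
Put
\[
\varphi=f\circ\Gamma+\delta^2\Phi,\qquad e_1=\delta^2e+C_*\mathbf 1_W .
\]
Here $C_*$ is chosen so that $|f(a)-f(\Gamma y)|\le C_*\rho(y)^\alpha$ for all pairs $(y,a)$ as in Lemma \ref{l:obstacle}. This is possible since $f$ is $\alpha$-H\"older. By Lemma \ref{l:obstacle} and \eqref{gL2},
\begin{equation}\label{L2total}
\|\Delta^{\alpha/2}\varphi\|_2^2+\|e_1\|_2^2\le C\delta^4\lambda\|\nu\|+C_* .
\end{equation}

We first bound $U\nu'$ from below. Let $y$ and $a$ be as in \eqref{onW}. Use the identity in \eqref{newkernel} for $|z'-y|>4\rho(y)$, and the inequality for the other $z$. With \eqref{far}, this gives
\begin{equation}\label{lower}
U\nu'(y)\ge\varphi(y)-\rho(y)^\alpha e_1(y)\quad\text{for a.e. }y\in W .
\end{equation}
Outside $W$ we have $\rho\ge\dist(F',\R^m\setminus W)>0$, so $|\varphi|\le C_*$ there. Therefore
\begin{equation}\label{tail}
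U\nu'(y)\ge\varphi(y)-C_*\log(2+|y|),\qquad y\notin W .
\end{equation}

For the upper bound, fix a stopping ball $B(x,r)=B(x_i,r_i)$. It is contained in $W$ if $\lambda$ is large. Let $a=\Gamma x\in F$. By \eqref{cone}, $Q_\delta(a-z)\le\frac12|x-z'|^{-s}$ for $\nu$ almost every $z$. In particular $U\nu'(x)<\infty$, by \eqref{onF}. Write $J=J\nu'(x,r)$.

If $y\in B(x,r/4)$, then $\frac34r\le\rho(y)\le\frac54r$. So $|x-y|\le\rho(y)/2$ and $B(y,4\rho(y))\subset B(x,6r)$. By \eqref{newkernel}, \eqref{onF}, \eqref{far} and Lemma \ref{l:mean},
\begin{align}
U\nu'(x)&\le f(a)+\delta^2\int_{|z'-y|>4\rho(y)}Q_\delta(a-z)\,d\nu(z)+\delta^2\int_{B(x,6r)}|x-\zeta|^{-s}\,d\nu'(\zeta)\notag\\
&\le\varphi(y)+\rho(y)^\alpha e_1(y)+C\delta^2r^\alpha J .\label{upper}
\end{align}

Average \eqref{upper} against $q_r(x-y)$, average \eqref{lower} and \eqref{tail} against $p_r(x-y)$, and subtract. Since $q_r\lesssim p_r$, we obtain
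\[
J\le r^{-\alpha}((q_r-p_r)*\varphi)(x)+C\int\frac{\rho(y)^\alpha e_1(y)}{(r+|x-y|)^{m+\alpha}}\,dy+C\delta^2J+C_* .
\]
For small $\delta$ the term $C\delta^2J$ is absorbed. Let $\zeta\in B(x,r)$. Then $\rho(y)+|\zeta-y|\le2(r+|x-y|)$ for all $y$, so the integral is $\lesssim\Sm e_1(\zeta)$. The first term is estimated by Lemma \ref{l:max}. Finally, $J\gtrsim\lambda$ by Lemma \ref{l:mean}. For large $\lambda$ we conclude that
\[
\lambda\lesssim\MM(\Delta^{\alpha/2}\varphi)(\zeta)+\Sm e_1(\zeta),\qquad\zeta\in\bigcup_iB(x_i,r_i).
\]
Square this and integrate. By \eqref{packing} and \eqref{L2total},
\[
c\lambda\|\nu\|\le\lambda^2\sum_ir_i^m\le C\delta^4\lambda\|\nu\|+C_* .
\]
If $C\delta^4<c$, this fails for large $\lambda$. Proposition \ref{p:core} is proved, and with it Theorems \ref{technical} and \ref{main}. \qed

\section{Measures near a sphere}\label{s:spheres}

From now on we write $u_\tau=-U\tau$, so that
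\[
\nabla u_\tau(x)=\int\frac{x-z}{|x-z|^{s+2}}\,d\tau(z).
\]
We use the following elementary facts. Suppose that probability measures $\tau_j$ on a fixed compact set satisfy $\tau_j(B(x,r))\le Cr^t$ with $t>s+1$. If $\tau_j\to\tau$ weakly, then $u_{\tau_j}\to u_\tau$ in $C^1_{\mathrm{loc}}$. If also $t<s+2$, the gradients are uniformly $(t-s-1)$-H\"older continuous.

Let $n>s+1$ be an integer, and let $\sigma$ be the uniform probability measure on $S^n\subset\R^{n+1}$. Then $u_\sigma(x)=\phi(|x|)$ is $C^1$, and has positive Laplacian off the sphere. So $r^n\phi'(r)$ is strictly increasing, and $\phi'>0$ on $(0,\infty)$. Write $\hat x=x/|x|$ and $\mathcal A_\eta=\{x:||x|-1|\le\eta\}$.

\begin{lemma}\label{l:sphere}
Let $\epsilon>0$, and let $\eta>0$ be small enough. Let $\tau$ be a probability measure on $\mathcal A_\eta$ whose image under $x\mapsto\hat x$ is $\sigma$. Then $|\nabla u_\tau-\nabla u_\sigma|\le\epsilon$ on $B(0,2)$, and
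\begin{equation}\label{inout}
\min_{|x|=1+\eta}u_\tau>\max_{|x|=1-\eta}u_\tau .
\end{equation}
\end{lemma}

\begin{proof}
We have $\tau(B(x,r))\lesssim r^n$, and $\tau\to\sigma$ weakly as $\eta\to0$. This gives the first claim.

For the second, let $h(x)=|x|-1$ and $x_\lambda=(1+\lambda h(x))\hat x$, for $\lambda\in[0,1]$. If $x,z\in\mathcal A_\eta$, then
\[
-\partial_\lambda k(x_\lambda-z_\lambda)=\frac{(x_\lambda-z_\lambda)\cdot(h(x)\hat x-h(z)\hat z)}{|x_\lambda-z_\lambda|^{s+2}} .
\]
At $\lambda=0$ this equals $\frac12(h(x)+h(z))|\hat x-\hat z|^{-s}$. For other $\lambda$ it differs from that value by
\[
O\big(\eta\min\{|\hat x-\hat z|^{-s-1},\ \eta|\hat x-\hat z|^{-s-2}\}\big).
\]
Since $n>s+1$, integration gives, uniformly in $x\in\mathcal A_\eta$ and in $\tau$,
\[
u_\tau(x)=\phi(1)+\frac12\int\frac{h(x)+h(z)}{|\hat x-\hat z|^s}\,d\tau(z)+o(\eta).
\]
The numerator is non-negative if $h(x)=\eta$, and non-positive if $h(x)=-\eta$. As $|\hat x-\hat z|\le2$, the two sides of \eqref{inout} differ by at least $2^{-s}\eta+o(\eta)$.
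\end{proof}

\begin{proof}[Proof of Theorem \ref{holder}(b)]
Take $n=m$ and $t=s+1+\beta<m$. Let $\sigma_0$ be a probability measure on $S^m$, supported on a set of dimension $t$, with $\sigma_0(B(x,r))\le Cr^t$. Choose averages $\sigma_j$ of finitely many rotated copies of $\sigma_0$ so that $\sigma_j\to\sigma$ weakly. They satisfy the same bound.

Fix $\eta$ as in Lemma \ref{l:sphere} for $\epsilon=\phi'(1)/4$, so small that $\phi'\ge\frac34\phi'(1)$ on $[1-\eta,1+\eta]$. Let $X=\{h\in C(S^m):|h|\le\eta\}$. For $h\in X$, let $\tau_{j,h}$ be the image of $\sigma_j$ under $\omega\mapsto(1+h(\omega))\omega$. These measures satisfy $\tau_{j,h}(B(x,r))\le C'r^t$. As $j\to\infty$, every weak limit of a sequence $\tau_{j,h_j}$ is of the kind considered in Lemma \ref{l:sphere}. We can therefore fix $j$ so large that, for every $h\in X$, the potential $u_h$ of $\tau_{j,h}$ satisfies \eqref{inout} and has radial derivative at least $\phi'(1)/4$ on $\mathcal A_\eta$.

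Let $c_h$ be the mean of the two sides of \eqref{inout} for $u_h$. The level set $\{u_h=c_h\}\cap\mathcal A_\eta$ is the radial graph of a function $Th\in X$. By the implicit function theorem, $T(X)$ is bounded in $C^{1,\beta}$. The map $T$ is continuous, so Schauder's theorem gives $h$ with $Th=h$. The measure $\tau_{j,h}$ is then supported on the $C^{1,\beta}$ graph of $h$, and its potential is constant on that graph. By Theorem \ref{frostman} it is the equilibrium measure. Its support has dimension $t$.
\end{proof}

\section{Cantor sets in codimension two}\label{s:cantor}

In this section $s=m-1$ and $n=m+1$. We work in $\R^{n+1}=\R^n\times\R$, with last basis vector $\ee$. The gradient of $-k$ is $w/|w|^n$, so $k$ is the Newtonian kernel of the hyperplane $\R^n$ (logarithmic if $n=2$). Implicit constants depend only on $m$.

\subsection{A splitting which increases the field}
Let $\BB$ be the unit ball of $\R^n$. Let $\nu_0$ be the probability measure on $\BB$ with density proportional to $|v|^2$.

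\begin{lemma}\label{l:gain}
The following holds for all large enough $M$. Let $\tau$ be a probability measure on $\BB\times[-1,1]$ which projects to $\nu_0$, and let $\xi\in\BB\times[-1,1]$. If $z\mapsto Mz\cdot\ee+u_\tau(z)$ is constant on $\spt\tau\cup\{\xi\}$, then
\[
|M\ee+\nabla u_\tau(\xi)|^2\ge M^2+\frac1{n+5}.
\]
\end{lemma}

\begin{proof}
Suppose that this fails along a sequence with $M\to\infty$. Since $\tau(B(x,r))\lesssim r^n$, we have $|\nabla u_\tau|\lesssim1$. By the hypothesis, $|(z-\xi)\cdot\ee|\lesssim1/M$ on $\spt\tau$. After a vertical translation and passing to a subsequence, $\xi\to v\in\BB$ and $\tau\to\nu_0$. Thus $u_\tau\to u_0:=u_{\nu_0}$ in $C^1_{\mathrm{loc}}$. The hypothesis also gives
\[
M\ee\cdot\nabla u_\tau(\xi)=\int\frac{M(\xi-z)\cdot\ee}{|\xi-z|^n}\,d\tau(z)=-\int\frac{u_\tau(\xi)-u_\tau(z)}{|\xi-z|^n}\,d\tau(z).
\]
In the last integral, the region $|\xi-z|\le b$ contributes $O(b)$. So we may pass to the limit, and $|M\ee+\nabla u_\tau(\xi)|^2-M^2$ tends to
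\[
G(v)=|\nabla u_0(v)|^2-2\int\frac{u_0(v)-u_0(z)}{|v-z|^n}\,d\nu_0(z).
\]

We compute $G$. Since $\nu_0(B(0,r))=r^{n+2}$, Newton's theorem gives $\nabla u_0(v)=|v|^2v$ on $\BB$. So $u_0=|v|^4/4+\mathrm{const}$ there. Let $r=|v|$. By the Poisson formula for a ball, the mean of $|v-z|^{-n}$ over the sphere $|z|=b$ of $\R^n$ is $\max\{r,b\}^{2-n}/|r^2-b^2|$. Therefore
\begin{align*}
G(v)&=r^6-\frac{n+2}2\int_0^1\sgn(r-b)\,(r^2+b^2)\max\{r,b\}^{2-n}\,b^{n+1}\,db\\
&=\frac{r^6}{n+4}+\frac{n+2}2\int_r^1(r^2+b^2)\,b^3\,db\\
&\ge\frac{r^6}{n+4}+\frac{n+2}{12}(1-r^6)\ \ge\ \frac1{n+4}.
\end{align*}
This is a contradiction.
\end{proof}

\subsection{Configurations}
The parameters are chosen in the following order.
\begin{itemize}
\item $\epsilon>0$ is small, depending on $m$, and $\eta\in(0,\epsilon)$ is as in Lemma \ref{l:sphere}.
\item $M$ is so large that Lemma \ref{l:gain} holds for it and all larger values, and $M\ge20C_1$. Here $C_1=C_1(m)\ge1$ is the constant of Lemma \ref{l:taylor} below.
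\item $\Lambda\ge1$ is any number with $\Lambda^2\le1+1/((n+6)M^2)$. In particular $\Lambda\le2$.
\item $L$ is large, depending on $\epsilon$ and $M$.
\item $N$ is a large integer, depending on $\epsilon,\eta,M,L$, but not on $\Lambda$.
\end{itemize}
The symbol $o(1)$ refers to $N\to\infty$, uniformly in $\Lambda$ and in all the choices below. Put
\[
\varrho=(\Lambda N)^{-1/m},\qquad r_0=1,\qquad r_j=L\varrho^j,\qquad\theta_j=N^{-j}r_j^{-m}=L^{-m}\Lambda^j\quad(j\ge1).
\]
Note that $r_{j+1}/r_j=o(1)N^{-1/n}$ for all $j\ge0$.

Fix $cN^{-1/n}$-separated points $v_1,\dots,v_N\in\BB$ and $\omega_1,\dots,\omega_N\in S^n$ whose normalised counting measures converge weakly to $\nu_0$ and $\sigma$ as $N\to\infty$. This is possible with $c=c(m)$, because the two measures have bounded densities. Fix also a continuous family of rotations $\Rot(\xi)$, $\xi\in\BB$, such that $\Rot(\xi)\ee=(\xi,1)/|(\xi,1)|$.

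Let $I$ range over the finite words in the letters $1,\dots,N$. A \emph{configuration} assigns to every non-empty word a \emph{height} $h_I$ and a \emph{tilt} $\xi_I\in\BB$. We require $h_I\in[-\eta,\eta]$ if $|I|=1$, and $h_I\in[-1,1]$ if $|I|\ge2$. A configuration determines rotations $R_I$ and points $x_I$ as follows. For a single letter $i$, let $R_i^-$ be a fixed rotation taking $\ee$ to $\omega_i$. For a longer word $Ii$, let $R_{Ii}^-=R_I$. Define
\[
R_I=R_I^-\Rot(\xi_I),\qquad x_i=(1+h_i)\omega_i,\qquad x_{Ii}=x_I+r_{|I|}R_I(v_i,h_{Ii}),
\]
and $e_I=R_I\ee$.

Along every infinite word the points $x_I$ converge. Let $K$ be the set of limits, and $K_I$ the part coming from words which begin with $I$. Let $\mu$ be the probability measure with $\mu(K_I)=N^{-|I|}$. For $|I|=j\ge1$ we have $K_I\subset B(x_I,2r_j)$. For $|I|=j\ge0$, the sets $K_{I1},\dots,K_{IN}$ are at mutual distances $\gtrsim N^{-1/n}r_j$, which is much larger than $r_{j+1}$. So for every configuration, $K$ is a Cantor set, and $\mu$ is Ahlfors regular of dimension
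\begin{equation}\label{dim}
t=\frac{m\log N}{\log(\Lambda N)}>m-1 .
\end{equation}
In particular $\mu$ is comparable to $\HH^t|_K$, and $u:=u_\mu$ is continuous.

Let $a_I$ be the $\mu$-average of $u$ over $K_I$. For non-empty $I$, define the \emph{external field}
\[
E_I=\int_{K\setminus K_I}\frac{x_I-z}{|x_I-z|^n}\,d\mu(z).
\]
We look for a configuration in which all the numbers $a_I$ agree.

\subsection{Estimates valid for every configuration}
Let $|I|=j\ge0$. By separation, a ball of radius $\ell$ meets $\lesssim1+N(\ell/r_j)^n$ of the sets $K_{Ii}$. Thus
\begin{equation}\label{growth}
\mu(K_I\cap B(x,\ell))\lesssim N^{-j}\big((\ell/r_j)^n+1/N\big).
\end{equation}
Summing over dyadic annuli, we get for all $x$ and $b>0$
\begin{equation}\label{dini}
\int_{K_I\cap\{r_{j+1}\le|x-z|\le br_j\}}|x-z|^{-m}\,d\mu(z)\lesssim bN^{-j}r_j^{-m}+\theta_{j+1}.
\end{equation}
Also by \eqref{growth}, $\mu(B(x,\ell))\lesssim\theta_l\ell^m$ when $r_{l+1}\le\ell\le r_l$ and $l\ge1$. Suppose we \emph{truncate} the kernel at scale $r_{j+1}$, replacing $k(w)$ by $k(\max\{|w|,r_{j+1}\})$. This changes the potential of any restriction of $\mu$ by at most
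\begin{equation}\label{trunc}
\int_0^{r_{j+1}}\frac{\mu(B(x,\ell))}{\ell^m}\,d\ell\lesssim\sum_{l>j}\theta_lr_l\lesssim\theta_{j+1}r_{j+1}.
\end{equation}

\begin{lemma}\label{l:taylor}
Let $|I|=j\ge1$. On $B(x_I,20r_j)$, the gradient of $-U(\mu|_{K\setminus K_I})$ equals $E_I+o(1)\theta_j$. For $x,y$ in this ball and every letter $i$,
\begin{equation}\label{taylor}
|u(x)-u(y)-E_I\cdot(x-y)|\le C_1\theta_j(|x-y|+r_{j+1}),\qquad|E_{Ii}-E_I|\le C_1\theta_j .
\end{equation}
\end{lemma}

\begin{proof}
Let $I_l$ be the word formed by the first $l$ letters of $I$. For $l<j$, the set $K_{I_l}\setminus K_{I_{l+1}}$ is at distance $\gtrsim N^{-1/n}r_l$ from $B(x_I,20r_j)$. By \eqref{growth}, the Hessian of its potential on that ball is $\lesssim N^{-l}r_l^{-n}\log N$. The ratio of this bound for $l$ to the same expression for $l+1$ is at most $L^nN^{-1/m}$. So the sum over $l<j$ is $o(1)N^{-j}r_j^{-n}=o(1)\theta_j/r_j$. This proves the first claim.

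By \eqref{dini}, the potential of $\mu|_{K_I}$ truncated at scale $r_{j+1}$ is $C\theta_j$-Lipschitz on the ball. With \eqref{trunc}, this gives the first inequality in \eqref{taylor}. The second follows from the first claim and \eqref{dini}.
\end{proof}

For $|I|=j\ge1$, let $\tau_I$ be the image of $N^j\mu|_{K_I}$ under $x\mapsto R_I^{-1}(x-x_I)/r_j$. Its \emph{children} and their \emph{centres} are the images of the sets $K_{Ii}$ and the points $x_{Ii}$. For the empty word, let $\tau_I=\mu$, with children $K_i$ and centres $x_i$.

\begin{lemma}\label{l:limit}
Let $N\to\infty$. For each $N$ take any configuration and any word $I$, where the words are either all empty or all non-empty. Along a subsequence, $\tau_I$ converges weakly to a measure $\tau$. In the empty case, $\tau$ is as in Lemma \ref{l:sphere}. Otherwise $\tau$ lives on $\BB\times[-1,1]$ and projects to $\nu_0$. In both cases:
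\begin{itemize}
\item[(1)] $u_{\tau_I}\to u_\tau$ locally uniformly;
\item[(2)] at the centre of each child, the field generated by the other children equals $\nabla u_\tau+o(1)$.
\end{itemize}
\end{lemma}

\begin{proof}
The description of $\tau$ follows from the choice of the points $v_i$ and $\omega_i$, since the diameters of the children tend to zero. By \eqref{dini} and \eqref{trunc}, the functions $u_{\tau_I}$ are within $o(1)$ of a uniformly Lipschitz family. They converge to $u_\tau$ in $L^1_{\mathrm{loc}}$, and (1) follows.

For (2), the other children are at distance $\gtrsim N^{-1/n}$ from the centre. By \eqref{growth}, distances below $b$ therefore contribute $O(b)$ to the field. The same is true for $\tau$. The remaining part converges uniformly, by weak convergence.
\end{proof}

Combining Lemmas \ref{l:limit} and \ref{l:sphere}, we see that for large $N$ every configuration has the following properties:
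\begin{gather}
|E_i-\phi'(1)\omega_i|\le\phi'(1)/10\quad\text{for every letter }i,\label{root1}\\
a_i<a_{i'}\quad\text{whenever }h_i=-\eta\text{ and }h_{i'}=\eta,\label{root2}\\
|(u-u_\sigma)(x)-(u-u_\sigma)(y)|\le3\epsilon(|x-y|+r_1),\qquad x,y\in B(0,2).\label{root3}
\end{gather}
Only \eqref{root3} needs comment. Truncate the kernel at scale $r_1$. By \eqref{trunc}, this changes $u$ by $O(\theta_1r_1)$. By \eqref{dini} with $j=0$ and weak convergence, the gradient of the truncated potential is within $O(\theta_1)+o(1)$ of $\nabla u_\tau$, which is within $\epsilon$ of $\nabla u_\sigma$. Finally, $\theta_1\le2L^{-m}$ is much smaller than $\epsilon$.

\subsection{The fixed point}
We define a map from configurations to configurations. The new height of a word $Ii$, with $I$ possibly empty, is the point of its allowed interval nearest to
\[
h_{Ii}-(a_{Ii}-a_I).
\]
For the new tilt of a non-empty word $I$, write $(R_I^-)^{-1}E_I=(Y,Z)\in\R^n\times\R$, and take
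\[
\frac{Y}{\max\{|Y|,\,Z,\,\theta_{|I|}\}}\in\BB .
\]
In the product topology, the configurations form a compact convex set. The map from infinite words to $K$ depends continuously on the configuration in the uniform norm, and the regularity constants of $\mu$ are uniform. So each $a_I$ and each $E_I$ is continuous. By the Schauder--Tychonoff theorem, there is a fixed point. We work with it from now on. It has two properties.
\begin{itemize}
\item[(P1)] If $Z\ge\max\{|Y|,\theta_{|I|}\}$, then $E_I=|E_I|e_I$.
\item[(P2)] If the numbers $a_{I1},\dots,a_{IN}$ are not all equal, then there are letters $i,i'$ such that $a_{Ii}>a_{Ii'}$, the height $h_{Ii}$ is minimal in its interval, and $h_{Ii'}$ is maximal.
\end{itemize}
For (P2), note that $a_I$ is the mean of the $a_{Ii}$, and choose $a_{Ii}>a_I>a_{Ii'}$.

\begin{proposition}\label{p:induction}
For every non-empty word $I$,
\begin{equation}\label{strong}
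E_I=|E_I|e_I\quad\text{and}\quad|E_I|\ge M\theta_{|I|} .
\end{equation}
Moreover, $u$ is constant on $K$.
\end{proposition}

\begin{proof}
By \eqref{root2} and (P2), the numbers $a_i$ are all equal. By \eqref{root1} and (P1), the claim \eqref{strong} holds for $|I|=1$, provided $L$ is large.

Assume \eqref{strong} for a word $I$ of length $j$. Suppose that $h_{Ii}=-1$ and $h_{Ii'}=1$. For $x\in K_{Ii'}$ and $y\in K_{Ii}$, we have $e_I\cdot(x-y)\ge r_j$ and $|x-y|+r_{j+1}\le5r_j$. So \eqref{taylor} gives $u(x)-u(y)\ge(M-5C_1)\theta_jr_j>0$. In view of (P2),
\begin{equation}\label{balanced}
a_{I1}=\dots=a_{IN}=a_I .
\end{equation}

Now fix a letter $i$. Since $|E_{Ii}-E_I|\le C_1\theta_j\le|E_I|/20$, the hypothesis of (P1) holds for $Ii$. So $E_{Ii}=|E_{Ii}|e_{Ii}$. It remains to bound $|E_{Ii}|$ from below. If $|E_I|>4M\theta_j$, then $|E_{Ii}|\ge3M\theta_j\ge M\theta_{j+1}$.

If instead $M\theta_j\le|E_I|\le4M\theta_j$, we claim that
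\begin{equation}\label{gain}
|E_{Ii}|^2\ge|E_I|^2+\frac{\theta_j^2}{n+6},
\end{equation}
as long as $N$ exceeds a threshold independent of $I$, $\Lambda$ and the configuration. Otherwise there is a sequence of counterexamples with $N\to\infty$, all satisfying \eqref{strong} and \eqref{balanced}. Pass to a subsequence along which $|E_I|/\theta_j\to M'\ge M$, the centres $(v_i,h_{Ii})$ converge to a point $\xi$, and $\tau_I\to\tau$. By Lemmas \ref{l:taylor} and \ref{l:limit}, uniformly for $|z|\le2$,
\begin{align*}
u(x_I+r_jR_Iz)&=\mathrm{const}+\theta_jr_j\big(M'z\cdot\ee+u_\tau(z)+o(1)\big),\\
R_I^{-1}E_{Ii}&=\theta_j\big(M'\ee+\nabla u_\tau(\xi)+o(1)\big).
\end{align*}
The children of $\tau_I$ shrink to points. So the first line and \eqref{balanced} show that $M'z\cdot\ee+u_\tau(z)$ is constant on $\spt\tau\cup\{\xi\}$. The second line then contradicts Lemma \ref{l:gain}. This proves \eqref{gain}. By the choice of $\Lambda$,
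\[
|E_{Ii}|^2\ge\Big(M^2+\frac1{n+6}\Big)\theta_j^2\ge M^2\Lambda^2\theta_j^2=M^2\theta_{j+1}^2 .
\]
The induction is complete. By \eqref{balanced}, all the averages $a_I$ agree. Since $u$ is continuous, it is constant on $K$.
\end{proof}

\subsection{Proof of Theorem \ref{cantor}}
By Proposition \ref{p:induction} and Theorem \ref{frostman}, $\mu$ is the equilibrium measure on $K$. As $\Lambda$ runs through its allowed range, the dimension \eqref{dim} covers an interval $[m-\kappa,m]$. This proves the first assertion.

For (a), let $t=m$, so that $0<\HH^m(K)<\infty$. At almost every point $x$ of an $m$-rectifiable subset of $K$, the ratio $\HH^m(K\cap B(x,r))/r^m$ has a positive finite limit as $r\to0$, see \cite[Chapters 6 and 16]{Mat}. But $K\cap B(x,4r_j)=K\cap B(x,8r_j)$ for all $x\in K$ and $j\ge1$. So $K$ is purely unrectifiable.

For (b), let $m=1$ and $\Lambda>1$. Let $c$ be the value of $u$ on $K$. By Theorem \ref{frostman}, $\mu$ is the equilibrium measure on every compact set between $K$ and $\{u\le c\}$. We find the curve by joining the pieces of $K$ inside the open set $\{u<c\}$. Put
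\[
y_\emptyset=0,\qquad y_I=x_I-10r_{|I|}e_I\quad(|I|\ge1).
\]
We claim that every segment $[y_I,y_{Ii}]$ lies in $\{u<c\}$.

First let $|I|=j\ge1$, and take $x\in K_{Ii}$. By \eqref{taylor} and \eqref{strong}, $e_{Ii}\cdot e_I\ge0.9$. It follows that both $y=y_I$ and $y=y_{Ii}$ satisfy
\[
e_I\cdot(x-y)\ge\tfrac14(|x-y|+r_{j+1}).
\]
This condition is convex in $y$, so it holds on the whole segment. There, \eqref{taylor} gives
\[
c-u(y)\ge(M/4-C_1)\theta_j(|x-y|+r_{j+1})>0 .
\]

Next let $y=\lambda y_i$ with $0\le\lambda\le1$, and take $x\in K_i$. By \eqref{root1}, $|y_i|\le|x_i|-9r_1$. Hence
\[
|x|-|y|\ge7r_1+(1-\lambda)|y_i|\ge\tfrac14(|x-y|+r_1).
\]
Since $\phi'>0$ on $(0,\infty)$ and $|x|$ is close to one, $u_\sigma(x)-u_\sigma(y)\gtrsim|x|-|y|$. For small $\epsilon$, \eqref{root3} now gives $u(y)<c$. The claim is proved.

The segments form a tree, and the curve will run around it. For every word $I$, choose points $y_I^0,\dots,y_I^N$ within $r_{|I|}$ of $y_I$. They are all distinct, except that $y_\emptyset^N=y_\emptyset^0$. Take them so close to $y_I$ that all the segments
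\[
[y_I^{i-1},y_{Ii}^0]\quad\text{and}\quad[y_{Ii}^N,y_I^i],\qquad1\le i\le N,
\]
still lie in $\{u<c\}$. Choosing the points one at a time, we can also arrange that no four are coplanar. Then the segments meet only at common endpoints, and they avoid $K$.

Define a path $\gamma_I$ from $y_I^0$ to $y_I^N$ recursively. For $i=1,\dots,N$ in turn, it follows $[y_I^{i-1},y_{Ii}^0]$, then $\gamma_{Ii}$, then $[y_{Ii}^N,y_I^i]$. The part of the path belonging to $I$ has diameter $\lesssim r_{|I|}$. So the recursion converges to a continuous closed curve $\gamma=\gamma_\emptyset$, which traverses every segment once and passes once through every point of $K$. It is therefore a Jordan curve with $K\subset\gamma\subset\{u\le c\}$. Since $N\varrho=1/\Lambda<1$, its length is
\[
\lesssim\sum_{j\ge0}N^{j+1}r_j<\infty .
\]
This completes the proof of Theorem \ref{cantor}. \qed

\end{document}
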